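# Asymptotic MMSE of Polynomial Decoders in Compressed Sensing: A Universal Formula for Deterministic, Fourier and Random Sensing Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a vector $X\in\mathbb R^n$ with i.i.d. components from $Y=HX+W$, where $W$ is white Gaussian noise. The minimum mean-square error (MMSE) is often far below the error of every known efficient decoder, and message passing is conjectured to be optimal among efficient decoders. We prove this conjecture for decoders that are polynomials in $Y$ of degree up to $n^c$, where $c>0$ is an absolute constant. The coefficients may depend on $H$ arbitrarily, so unlimited preprocessing of the sensing matrix is allowed. The matrix needs to satisfy only a deterministic incoherence condition, with random column signs if the source is not symmetric. This covers i.i.d. matrices, orthogonally invariant matrices with any bounded spectrum, subsampled Fourier and Hadamard matrices, and explicit tight frames. For all but countably many noise levels, and every degree that tends to infinity within this range, the optimal error converges to a single-letter expression. It is given by the largest solution of the replica fixed-point equation and depends on $H$ only through its spectrum. We deduce the exact measurement rate at which the noise sensitivity of polynomial decoders becomes bounded.

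## I. Introduction

In compressed sensing, a signal $X\in\mathbb R^n$ is encoded by a sensing matrix $H\in\mathbb R^{k\times n}$, and a decoder estimates it from the noisy measurements $Y=HX+W$. We take the statistical point of view: $X$ is random, the measurement rate $k/n$ tends to $R$, and the figure of merit is the mean-square error.

Huleihel and Merhav [1] sought a rigorous single-letter description of the tradeoff between rate, noise and error, for i.i.d. matrices and a decoder of unlimited complexity. For Gaussian matrices and i.i.d. sources, the replica prediction for this tradeoff has since been proved [2], [3]. It involves a fixed-point equation that may have several solutions. Approximate message passing (AMP) [4], [5] reaches the solution with the largest error, while the MMSE may correspond to a much better one. For example, a Bernoulli–Gaussian source of sparsity $p$ can be recovered stably whenever $R>p$ [6], but AMP needs a strictly larger rate [7].

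Our goal is to determine the tradeoff when the complexity of the decoder is restricted, and to do so for the structured matrices used in applications. We measure complexity by polynomial degree, as in the low-degree framework [8]. Since a sensing matrix is fixed once and used many times, we restrict only the degree in $Y$.

Related work falls into two groups. The first concerns structured matrices. Tulino, Caire, Verdú and Shamai [9] derived the replica equation for unitarily invariant matrices, and Li, Fan, Sen and Wu [10] proved the resulting MMSE formula under a high-temperature condition. Orthogonal AMP (OAMP), also called vector AMP, reaches the largest solution of that equation [11]–[13]. The dynamics of such algorithms are the same for large classes of nearly deterministic matrices [14]–[17]. These universality theorems describe particular algorithms. Whether fundamental limits are universal as well is raised, for the Bayes risk, in [18].

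The second group concerns computational lower bounds. Celentano, Montanari and Wu [19] showed that AMP is optimal among first-order methods with Gaussian matrices and boundedly many iterations. For rank-one matrix estimation in Gaussian noise, Montanari and Wein [20] proved that AMP is optimal among polynomials of bounded degree. Sohn and Wein [21] found sharp recovery thresholds at polynomial degree. Li [22] and Fu, Jones, Sohn and Wein [23] extended [20] to growing degree, the latter to all degrees $o(n)$. These results concern polynomials in a data matrix with conditionally independent entries. We know of no published bound that matches message passing when the matrix is fixed, or has a general spectrum, even for bounded degree.

In this paper we find the asymptotic MMSE of polynomial decoders for every matrix in the universality class of Dudeja, Sen and Lu [15]. It equals the error of OAMP. The lower bound uses a dual certificate, an idea we take from [21]. The certificate is a sum over trees, whose connection to AMP appears in [20], [24]. Nearly orthogonal graph polynomials were used for low-degree bounds in [25], and summing out vertices of degree two is a standard step in [14], [16]. The new ingredients are a certificate that is exact for every fixed $H$, and a second-moment bound that keeps the sharp constant for trees with $n^c$ nodes without any independence among the entries of $H$.

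Section II sets up the problem, Section III states and discusses the result, and Section IV proves it. Section V concludes. The longer arguments are in three appendices.

## II. Notation Conventions and Problem Formulation

### A. Notation Conventions

We write $[n]=\{1,\dots,n\}$. For a matrix, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{\max}$ is the largest absolute entry. The Hermite polynomials $\mathrm{He}_r$ are monic, so that $\mathbb E\,\mathrm{He}_r(Z)^2=r!$ for a standard Gaussian $Z$. The letter $C$ denotes constants that do not depend on $n$ or on the degree. Graphs may have loops and parallel edges, and a loop adds two to the degree of its vertex.

### B. Model and Problem Formulation

The components of $X$ are i.i.d. with a sub-Gaussian law $P$ of positive variance. In scalar formulas, $X$ denotes a single component. We observe
$$Y=HX+W,\qquad W\sim\mathcal N(0,\beta^{-1}I_k),\qquad 0<\beta<\infty .$$
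Here $H=H_0S$, where $H_0$ is deterministic and $S$ is a diagonal matrix of independent uniform signs, known to the decoder. The objects $X,W,S$ are independent. The following condition on $H_0$ is that of [15].

**Definition 1 (Generic matrices).** A sequence $H_0=H_0(n)$, with $G_0=H_0^TH_0$, is *generic with spectrum* $\mu\ne\delta_0$ if $\|H_0\|$ is bounded, the empirical eigenvalue law of $G_0$ converges to $\mu$, and for each fixed $l\ge1$,
$$\Big\|G_0^l-\frac{\operatorname{tr}G_0^l}{n}I\Big\|_{\max}\le n^{-1/2+o(1)}. \tag{1}$$

Define the *degree-$d$ MMSE* by
$$D_n(d)=\frac1n\,\mathbb E_S\inf_f\ \mathbb E\big[\|X-f(Y)\|^2\mid S\big],$$
where each coordinate of $f:\mathbb R^k\to\mathbb R^n$ is a polynomial of degree at most $d$. The infimum is taken separately for each $H$, so the class contains all polynomials of degree $d$ in the pair $(H,Y)$. The value $D_n(1)$ is the linear MMSE. For fixed $n$, $D_n(d)$ decreases to the true MMSE as $d\to\infty$.

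**Remark 1.** If $P$ is symmetric, as for the Bernoulli–Gaussian source, the infimum does not depend on $S$. Our results then hold for the deterministic matrix $H_0$ itself.

**Remark 2.** The following sequences are generic, almost surely in the random cases, where we condition on $H_0$.

- Matrices with i.i.d. sub-Gaussian entries of mean zero and variance $1/n$. This follows from the entrywise Marchenko–Pastur law [26] by contour integration.
- Right-orthogonally invariant matrices with bounded norm and convergent spectrum, by concentration on the sphere.
- Matrices formed by keeping each row of an orthogonal matrix with entries $O(n^{-1/2})$ independently with probability $R$. Examples are the Hadamard, cosine and real Fourier transforms. Here $G_0^l=G_0$, and (1) follows from Hoeffding's inequality.
- Explicit frames such as $G_0=\frac12(I+\Gamma/\sqrt{n-1})$, where $\Gamma$ is a symmetric Paley conference matrix.

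## III. Main Result

Let $Z$ be a standard Gaussian independent of $X$. For $\tau>0$ and $v\ge0$, define
$$m(\tau)=\mathbb E\big(X-\mathbb E[X\mid X+\sqrt\tau Z]\big)^2,\qquad v(\tau)=\Big(\frac1{m(\tau)}-\frac1\tau\Big)^{-1},$$
$$L(v)=\Big(\int\frac{\beta\lambda}{1+\beta\lambda v}\,d\mu(\lambda)\Big)^{-1}-v,\qquad \Phi(\tau)=L(v(\tau)).$$
The map $\Phi$ is the state evolution of OAMP, and $\Phi(\tau)=\tau$ is the replica equation of [9]. Put
$$\tau^+=\max\{\tau:\Phi(\tau)=\tau\},\qquad \tau^-=\sup\{\tau:\Phi(\tau)>\tau\}.$$

**Theorem 1 (Asymptotic MMSE of polynomial decoders).** There is an absolute constant $c>0$ such that the following hold for every $P$, every $\beta$, and every generic sequence.

1. If $d_n\le n^c$, then $\liminf_n D_n(d_n)\ge m(\tau^-)$.
2. If $d_n\to\infty$, then $\limsup_n D_n(d_n)\le m(\tau^+)$.
3. For fixed $P$ and $\mu$, we have $\tau^-=\tau^+$ for all but countably many $\beta$.

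Consequently, outside this countable set,
$$\lim_{n\to\infty}D_n(d_n)=m(\tau^+)\qquad\text{whenever } d_n\to\infty \text{ and } d_n\le n^c .$$

The optimal error is therefore constant over a wide range of degrees, and neither the algebraic structure of $H$ nor any preprocessing can lower it. The fixed-point equation takes a simple form in the two most common cases:
$$\tau=\frac{\beta^{-1}+m(\tau)}R\quad\text{(i.i.d. entries)},\qquad\qquad \tau=\frac{\beta^{-1}+(1-R)v(\tau)}R\quad\text{(orthonormal rows)}.$$

We next consider the noise sensitivity, that is, the ratio of the error to the noise variance. Let
$$R_*=\sup_{\tau>0}\frac{m(\tau)}\tau .$$

**Corollary 1 (Phase transition).** Let $k/n\to R\in(0,1)$, $d_n\to\infty$ and $d_n\le n^c$.

1. If $R<R_*$, there is $D_0>0$, depending only on $P$ and $R$, such that $\liminf_n D_n(d_n)\ge D_0$ for every $\beta$ and every generic sequence.
2. If $R>R_*$, $\mu(\{0\})=1-R$ and $\Lambda=R^{-1}\int_{\lambda>0}\lambda^{-1}d\mu<\infty$, then for every $\beta$,
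$$\limsup_n\ \beta D_n(d_n)\le\frac{\Lambda R_*(1-R_*)}{R-R_*}.$$

*Proof.* Note that $m(\tau)/\tau=v(\tau)/(v(\tau)+\tau)$. Since $\mu(\{0\})\ge1-R$, we have $L(v)\ge v(1-R)/R$. Hence any $\tau$ with $m(\tau)>R\tau$ satisfies $\Phi(\tau)>\tau$, and we may take $D_0=m(\tau)$.

For the second claim, Jensen's inequality gives $L(v)\le(\Lambda/\beta+(1-R)v)/R$. Also $v(\tau)\le\tau R_*/(1-R_*)$. Therefore $\tau^+\le\Lambda(1-R_*)/(\beta(R-R_*))$, and $m(\tau^+)\le R_*\tau^+$. ∎

For a Bernoulli–Gaussian source of sparsity $p\in(0,1)$, we have $R_*>p$. Indeed, as $\tau\to0$, the error with known support is $p\tau-O(\tau^2)$, and uncertainty about the support adds at least a constant times $\tau^{3/2}$. Thus, for Gaussian matrices and $p<R<R_*$, the true MMSE is $O(1/\beta)$ by [6], while decoders of degree $n^c$ have an error floor.

No generic matrix removes this floor, whatever its spectrum. Spatially coupled matrices do allow efficient recovery at rates near $p$ [7], [27], but their coordinates are not homogeneous and they violate (1) on the diagonal.

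## IV. Proof of Theorem 1

### A. Proof Outline

For the lower bound, we construct a random variable $U_i$ such that $\mathbb E[X_if]=\mathbb E[U_if]$ for every polynomial $f$ of degree at most $d$ in the measurements. Then
$$\mathbb E(X_i-f)^2=\mathbb EX_i^2-\mathbb EU_i^2+\mathbb E(U_i-f)^2\ \ge\ \mathbb EX^2-\mathbb EU_i^2. \tag{2}$$
The variable $U_i$ may depend on the signal and the noise separately.

We obtain it by alternating two exact identities. A linear identity moves a derivative from one signal coordinate to the other coordinates and to the noise. A scalar identity replaces a derivative in one coordinate by a combination of derivatives of other orders. This produces a finite sum over trees. We then show that the trees are almost orthogonal, so that $\mathbb EU_i^2$ is controlled by state evolution.

For the upper bound, we analyze OAMP with polynomial denoisers by the same graph calculus.

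### B. Definitions

Let $\tilde X=X+\sigma_0Z'$, where $Z'$ is an independent standard Gaussian and $\sigma_0>0$ is chosen below. It has a smooth positive density $g$. Set $\delta\varphi=-(g\varphi)'/g$ and $\bar x(x)=\mathbb E[X\mid\tilde X=x]$.

Call $\psi$ a *test function* if it is smooth, compactly supported, and $\sup|\psi^{(l)}|\le C^{l+1}l!^2$ for all $l$. Such functions are dense in $C_c^\infty$, by convolution with a bump function of this class. Let $\mathcal C$ be the span of $1$, $\delta1$, $\bar x$, and all $\psi/g$ with $\psi$ a test function. For $\varphi\in\mathcal C$, $l\ge0$ and every polynomial $F$,
$$\mathbb E[\varphi(\tilde X)F^{(l)}(\tilde X)]=\mathbb E[\delta^l\varphi(\tilde X)F(\tilde X)],\qquad \|\delta^l\varphi(\tilde X)\|_2\le C_\varphi^{\,l+1}\,l!^2. \tag{3}$$
For $\psi/g$ this is immediate. For the other generators it follows from
$$\delta^l1=\sigma_0^{-l}\,\mathbb E[\mathrm{He}_l(Z')\mid\tilde X],\qquad \delta^l\bar x=\sigma_0^{-l}\,\mathbb E[X\,\mathrm{He}_l(Z')\mid\tilde X].$$

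**Definition 2 (Trees).** A *tree* is finite and rooted, and the children of each node are ordered. Its nodes are listed breadth first. Each non-root node is a *live node*, a *repeat leaf* or a *noise leaf*. The root and the live nodes are called *principal*, and each principal node $u$ carries a function $\varphi_u$.

An *$i$-labeling* assigns a label $j_u\in[k]$ to each noise leaf and a label $j_u\in[n]$ to every other node. The root has label $i$, the principal nodes have distinct labels, and each repeat leaf has the label of an earlier principal node.

**Definition 3 (Tree variables).** Let $M\in\mathbb R^{n\times n}$ and $V\in\mathbb R^{n\times k}$. Let $\tilde X_1,\dots,\tilde X_n$ be i.i.d. as above, and let $Z_1,\dots,Z_k$ be independent standard Gaussians. Writing $u^-$ for the parent of $u$, put
$$U_T(i)=\sum_{i\text{-labelings}}\ \prod_{u\text{ live or repeat}}M_{j_{u^-}j_u}\prod_{u\text{ noise}}V_{j_{u^-}j_u}\prod_{u\text{ principal}}(\delta^{\rho_u}\varphi_u)(\tilde X_{j_u})\prod_{a=1}^k\mathrm{He}_{\alpha_a}(Z_a). \tag{4}$$
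Here $\rho_u$ counts the repeat leaves with label $j_u$, and $\alpha_a$ counts the noise leaves with label $a$.

### C. Auxiliary Results

We first record some properties of $\Phi$. The Fisher information of $X+\sqrt\tau Z$ is
$$J(\tau)=\frac{\tau-m(\tau)}{\tau^2}=\frac1{v(\tau)+\tau}.$$
Stam's inequality, $1/J(\tau+t)\ge1/J(\tau)+t$, shows that $v(\tau)$ is nondecreasing. Comparison with linear estimation gives $0<v(\tau)\le\operatorname{Var}X$. Differentiation and the Cauchy–Schwarz inequality give $L'\ge0$.

Thus $\Phi$ is continuous and nondecreasing, with values in $[L(0),L(\operatorname{Var}X)]\subset(0,\infty)$. It follows that $0<\tau^-\le\tau^+<\infty$, and that the iterates of $\Phi$ started at $L(\operatorname{Var}X)$ decrease to $\tau^+$.

**Lemma 1 (Linear step).** If $v>0$ and $L(v)>\tau$, there is a polynomial $\chi$ with $\int\chi\,d\mu=0$ and
$$\frac1v\int\chi^2d\mu+\beta\int\lambda(1-\chi)^2d\mu<\frac1\tau .$$

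*Proof.* Let $\eta=\int(1+\beta\lambda v)^{-1}d\mu$, so that $L(v)=v\eta/(1-\eta)$. The choice $1-\chi=\eta^{-1}(1+\beta\lambda v)^{-1}$ has $\int\chi\,d\mu=0$ and makes the left side equal to
$$\frac1v\Big(\int(1-\chi)^2(1+\beta\lambda v)\,d\mu-1\Big)=\frac{1-\eta}{v\eta}=\frac1{L(v)}.$$
Approximate this function uniformly on the support of $\mu$ by a polynomial, and subtract the mean. ∎

**Lemma 2 (Scalar step).** Let $\tau>\sigma_0^2$, $\gamma=1/(\tau-\sigma_0^2)$ and $\varepsilon>0$. There are an integer $r_0$ and functions $a_r,b_r\in\mathcal C$, $0\le r\le r_0$, with the following properties, where all functions are evaluated at $\tilde X$. For every polynomial $F$,
$$\mathbb E[XF]=\sum_r\mathbb E[a_rF^{(r)}],\qquad \mathbb E[F']=\sum_r\mathbb E[b_rF^{(r)}]. \tag{5}$$
Moreover, $\mathbb Eb_0=\mathbb Eb_1=0$, and
$$\sum_r r!\,\gamma^r\,\mathbb Ea_r^2\le\mathbb EX^2-m(\tau)+\varepsilon,\qquad \sum_r r!\,\gamma^r\,\mathbb Eb_r^2\le\frac1{v(\tau)}. \tag{6}$$

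The proof is in Appendix A.

### D. Main Steps in the Proof of Theorem 1

**Part 1.** Fix $\tau$ with $\Phi(\tau)>\tau$, and take $\chi$ from Lemma 1 with $v=v(\tau)$. Let $K$ bound $\|H\|$, and define $\beta_1$ by $\beta_1^{-1}=\beta^{-1}-\sigma_0^2K^2$. Choose $\sigma_0^2<\tau$ so small that $\beta_1>0$ and
$$\frac\nu{v(\tau)}+q<\frac1\tau,\qquad\text{where}\quad \nu=\int\chi^2d\mu,\quad q=\beta_1\int\lambda(1-\chi)^2d\mu. \tag{7}$$

Consider the measurements $\tilde Y=H\tilde X+Z/\sqrt{\beta_1}$. Adding independent Gaussian noise of covariance $\sigma_0^2(K^2I-HH^T)$ to $\tilde Y$ reproduces the joint law of $(X,Y)$. Averaging a decoder over this noise increases neither its degree nor its error. It therefore suffices to treat polynomials in $\tilde Y$.

With $G=H^TH$, set
$$M=\chi(G)-\frac{\operatorname{tr}\chi(G)}nI,\qquad V=\sqrt{\beta_1}\,(I-M)H^T .$$
Fix $\varepsilon>0$ and apply Lemma 2. In the rest of this section and in Appendix B, each node has at most $r_0$ children. A root with $r$ children carries $a_r$, and a live node with $r$ children carries $b_r$. For $d\ge1$, define
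$$U_i=\sum_{T:\ |T|\le2d}U_T(i),$$
where $|T|$ is the number of nodes.

**Lemma 3 (Exact certificate).** For every fixed $H$ and every polynomial $f$ of degree at most $d$, we have $\mathbb E[X_if(\tilde Y)]=\mathbb E[U_if(\tilde Y)]$.

*Proof.* Let $F(x,z)=f(Hx+z/\sqrt{\beta_1})$. Then $\nabla_xF=\sqrt{\beta_1}H^T\nabla_zF$. Hence, on $F$ and on all its derivatives,
$$\partial_{x_l}=\sum_jM_{lj}\,\partial_{x_j}+\sum_aV_{la}\,\partial_{z_a}. \tag{8}$$

By (5), $\mathbb E[X_iF]=\sum_r\mathbb E[a_r(\tilde X_i)\,\partial_{x_i}^rF]$. Represent the $r$th term by a root with $r$ *pending* children, one for each derivative. Repeatedly take the first pending node in breadth-first order and expand its derivative by (8). There are three kinds of terms.

- A term $\partial_{z_a}$ makes the node a noise leaf with label $a$.
- A term $\partial_{x_j}$, where $j$ is the label of an existing principal node, makes it a repeat leaf with label $j$.
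- For any other $\partial_{x_j}$, the functions accumulated so far do not depend on $\tilde X_j$. By (5), we may replace $\partial_{x_j}$ by $\sum_rb_r(\tilde X_j)\partial_{x_j}^r$ inside the expectation. The node becomes live, with label $j$ and $r$ pending children.

At every stage, each non-root node with at most one child contributes either a derivative of $F$ or a centered function of a coordinate. Distinct centered functions have distinct coordinates. If there are more than $d$ such nodes, every monomial of the differentiated polynomial misses one of these coordinates, so the term vanishes. A tree with more than $2d$ nodes has more than $d$ such nodes.

We may therefore discard a term as soon as its tree has more than $2d$ nodes, and the procedure terminates. Finally, remove the derivatives at repeat leaves by (3), and those at noise leaves by Gaussian integration by parts. The resulting terms are those in (4). ∎

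Given $\kappa>0$, assign weights to nodes as follows, and let $w(T)$ be the product of the weights in $T$.

| Node | Weight |
|---|---|
| root with $r$ children | $r!\,(\mathbb Ea_r^2+\kappa)$ |
| live node with $r$ children | $(\nu+\kappa)\,r!\,(\mathbb Eb_r^2+\kappa)$ |
| noise leaf | $q+\kappa$ |
| repeat leaf | $\kappa$ |

The main estimate, proved in Appendix B, is the following.

**Proposition 1 (Near orthogonality).** There is an absolute constant $c>0$ such that, for fixed $\kappa>0$, uniformly in $i$ and $d\le n^c$,
$$\mathbb EU_i^2\le(1+o(1))\sum_Tw(T).$$
The expectation includes the signs $S$.

By (6), (7) and $\gamma>1/\tau$, all sufficiently small $\kappa$ satisfy
$$(\nu+\kappa)\sum_{r\le r_0}r!\,\gamma^r(\mathbb Eb_r^2+\kappa)+q+2\kappa\le\gamma .$$
Induction on the height shows that the possible subtrees headed by a non-root node have total weight at most $\gamma$. Therefore
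$$\sum_Tw(T)\le\sum_{r\le r_0}r!\,\gamma^r(\mathbb Ea_r^2+\kappa).$$
Combine this with (2), (6), Lemma 3 and Proposition 1. Letting $n\to\infty$, then $\kappa\to0$, and then $\varepsilon\to0$ gives $\liminf_nD_n(d_n)\ge m(\tau)$. Taking the supremum over $\tau$ proves Part 1.

**Part 2** is proved in Appendix C.

**Part 3.** For each $\tau$, the value $\Phi(\tau)$ is strictly decreasing in $\beta$. So $\beta'<\beta$ implies $\tau^-(\beta')>\tau^+(\beta)$. The intervals $[\tau^-(\beta),\tau^+(\beta)]$ are thus pairwise disjoint, and only countably many have positive length. ∎

## V. Conclusion

We determined the asymptotic MMSE of polynomial decoders for all generic sensing matrices. It depends only on the source, the noise level and the spectrum, and message passing attains it. Below the rate $R_*$, no generic matrix permits stable recovery by decoders of degree $n^c$.

The theorem is unconditional, but it concerns polynomial decoders and does not rule out every efficient algorithm. The exponent $c$ produced by the proof is very small, and we have not tried to optimize it. Exactly noiseless measurements and the dependent sparsity patterns of [1] are not covered.

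## Appendix A: Proof of Lemma 2

Let $Z$ be a standard Gaussian independent of $(X,\tilde X)$. Put $\omega=\tilde X+Z/\sqrt\gamma$, so that $\omega-X$ is Gaussian with variance $\tau$. Let $h_r=\gamma^{r/2}\mathrm{He}_r(Z)$, and note that
$$\Big\|\sum_r\varphi_r(\tilde X)h_r\Big\|_2^2=\sum_rr!\,\gamma^r\,\mathbb E\varphi_r^2 .$$
Let $\mathcal N$ be the span of the variables $\varphi(\tilde X)h_r-\delta^r\varphi(\tilde X)$, where $r\ge1$ and $g\varphi$ is a test function. By (3), adding an element of $\mathcal N$ to $\sum_r\varphi_rh_r$ does not change the functional $F\mapsto\sum_r\mathbb E[\varphi_rF^{(r)}]$.

*We claim that the orthogonal complement of $\mathcal N$ in $L^2(\tilde X,Z)$ is $L^2(\omega)$.*

Integration by parts shows that $\mathcal N$ is orthogonal to smooth compactly supported functions of $\omega$, hence to $L^2(\omega)$.

Conversely, let $A\perp\mathcal N$ and put $A_r(x)=\mathbb E[A(x,Z)h_r]$. For every test function $\psi$ we have $\int\psi A_r=(-1)^r\int\psi^{(r)}A_0$. So $A_r=A_0^{(r)}$ as distributions. Since $\sum_rA_r^2/(r!\gamma^r)$ is locally integrable, the Sobolev inequality bounds $|A_0^{(r)}|$ on each compact set by $C\gamma^{r/2}\sqrt{(r+1)!}$. Thus $A_0$ is entire. For almost every $x$ and all $t$,
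$$\mathbb E\,A(x,Z+\sqrt\gamma\,t)=\sum_rA_r(x)\frac{t^r}{r!}=A_0(x+t).$$
In other words, the function $y\mapsto A(x,\sqrt\gamma(y-x))$ has Gaussian smoothing $A_0$, whatever the value of $x$. Gaussian smoothing is injective, so $A$ is a function of $\omega$. This proves the claim.

By the claim, $\bar x+\mathcal N$ contains elements arbitrarily close to $\mathbb E[\bar x\mid\omega]=\mathbb E[X\mid\omega]$. The latter has squared norm $\mathbb EX^2-m(\tau)$. Writing such an element as $\sum_ra_rh_r$ gives the functions $a_r$.

Likewise, $\delta1+\mathcal N$ contains elements $\tilde s=\sum_rs_rh_r$ arbitrarily close to
$$s=\mathbb E[\delta1\mid\omega]=\mathbb E[h_1\mid\omega],\qquad \mathbb Es^2=J(\tau).$$
Both $\tilde s$ and $h_1$ represent the functional $F\mapsto\mathbb EF'$. So does
$$\sum_rb_rh_r:=\frac{\tilde s-\alpha h_1}{1-\alpha},\qquad \alpha=\mathbb Es_1=\frac{\mathbb E[\tilde sh_1]}\gamma .$$
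We have $\mathbb Eb_1=0$ by construction, and $\mathbb Eb_0=0$ by taking $F=1$. As $\tilde s\to s$, we have $\alpha\to J/\gamma<1$, and the squared norm tends to
$$\frac J{1-J/\gamma}=\frac1{v(\tau)+\sigma_0^2}<\frac1{v(\tau)}.$$
This proves (6). ∎

## Appendix B: Proof of Proposition 1

Let $N=2d$, $\theta=1/240000$ and $\zeta=n^{-1/2+\theta}$. Write
$$VV^T=q_nI+\Delta_1,\qquad M^2=\nu_nI+\Delta_2,$$
with $\Delta_1,\Delta_2$ traceless. Then $q_n\to q$ and $\nu_n\to\nu$. The matrices $M,\Delta_1,\Delta_2$ are traceless polynomials in $G$ of fixed degree with bounded coefficients. They have bounded operator norms and, by (1), all their entries are at most $\zeta$ in absolute value for large $n$.

### A. Expansion into graphs

Expand $\mathbb EU_i^2$ over two trees $T,T'$, which we regard as having two colors, and over their labelings. The expectation over $Z$ matches the noise leaves of $T$ bijectively with those of $T'$. Summing over the common label of a matched pair produces an entry of $VV^T$.

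Group the remaining nodes into blocks according to their labels, and form a graph whose vertices are the blocks. The *root vertex* contains both roots. Each live node or repeat leaf gives an edge carrying $M$, from the block of its parent to its own block. Each noise pair gives an edge carrying $VV^T$ between the blocks of its two parents. The *value* of a graph is the sum, over injective vertex labelings with root label $i$, of the product of the entries on its edges.

The edges of live nodes are called *tree edges*, and all other edges are *extra*. We say that the edge of a repeat leaf *lands* on the block of that leaf. The tree edges of each color form a tree, which spans the vertices containing a principal node of that color.

Changing $S$ conjugates every edge matrix by a sign matrix. Averaging over $S$ therefore removes all graphs with a vertex of odd degree. The values of the remaining graphs do not depend on $S$.

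A block contains at most one principal node of each color. The expectation over $\tilde X$ gives it the factor
$$\mathbb E\big[\delta^{\rho_u}\varphi_u\cdot\delta^{\rho_{u'}}\varphi_{u'}\big], \tag{9}$$
where a missing color contributes $1$ inside the expectation. By (3), this factor is at most $CN^2$ per node in absolute value.

Call a block *one-sided* if it has only one color. Since $\mathbb E\,\delta^l\varphi=0$ for $l\ge1$ and $\mathbb Eb_0=\mathbb Eb_1=0$, a one-sided block with a nonzero factor is a single live node with at least two children. Its degree is even, so it is at least four.

### B. Pruning

First expand each noise edge as $q_nI+\Delta_1$. The first term can occur only if both parents lie in the same vertex, and it deletes the edge.

Next, as long as there is a non-root vertex of degree two, select one by a fixed rule. It is not one-sided, so it consists of two live nodes of opposite colors, and its only edges are their parent edges. Let $A,A'$ be the vertices containing the parents. Summing over its label gives
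$$\sum_{l\text{ unused}}M_{j_Al}M_{lj_{A'}}=\nu_n\mathbf 1\{A=A'\}+(\Delta_2)_{j_Aj_{A'}}-\sum_BM_{j_Aj_B}M_{j_Bj_{A'}}, \tag{10}$$
where $B$ ranges over the other vertices. Each term defines a graph without the selected vertex. The second term adds an extra edge carrying $\Delta_2$. A term of the last sum adds two extra edges, which we say land on $B$.

A pair of nodes is *cleanly removed* if we choose its $q_n$ term or its $\nu_n$ term. The following facts are preserved at every step.

- The graph is connected and its degrees are even. The tree edges of each color form a tree spanning the remaining vertices that contain a principal node of that color.
- A one-sided vertex never loses degree. If an edge lands on it, its degree is at least six.
- An edge carrying $\Delta_1$ or $\Delta_2$ joins a vertex containing a principal node of $T$ to a vertex containing one of $T'$.
- Once the noise edges have been expanded, no extra edge is deleted.
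- The children of a pruned vertex have all been cleanly removed, in pairs. In particular, its two nodes have equally many children.

A *term* is a choice of $T$, $T'$, the blocks, the noise matching, and one summand in each of these expansions. It ends with a graph $\Gamma$ in which all non-root degrees are at least four. Up to sign, its contribution is the product of the factors (9), the factors $q_n,\nu_n$ of the clean removals, and the value of $\Gamma$.

Call a non-root vertex of $\Gamma$ *smooth* if it has degree four and is joined to each of two distinct neighbors by one tree edge of each color. A smooth vertex consists of two live nodes. Each has one remaining child, and their other children were cleanly removed in pairs. So these two nodes also have equally many children.

The smooth vertices induce disjoint paths of double edges. Let $t$ be the number of these double edges, and let $e$ be the number of all other edges of $\Gamma$.

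### C. The value of the final graph

**Lemma 4.** The value of $\Gamma$ is at most $(CN^2n^{-\theta})^e(\nu_n+\zeta)^t$ in absolute value.

*Proof.* If $e=0$, then $\Gamma$ is the root alone and its value is $1$. Assume $e\ge1$.

Call a vertex *heavy* if it is the root or has degree at least six, and let $h$ be the total degree of the heavy vertices. The other vertices have degree four and are called *light*. An edge is *simple* if it is not a loop and has no parallel edge. A light vertex is of one of three kinds:

- an *odd* vertex has a simple edge;
- an *end* has only one neighbor other than itself;
- a *link* has double edges to two distinct neighbors.

Let $\ell$ be the number of odd vertices. At least $(\ell-h)/2$ simple edges join two light vertices. Choose $s$ of these edges greedily, so that no two share an endpoint or are joined by an edge. Each choice excludes at most $32$ candidates, so $s\ge(\ell-h)/64$. We show that
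$$e\le10^4(h+s). \tag{11}$$

Two light one-sided vertices of the same color cannot be joined by a double edge. Indeed, no edge lands on either of them, no $\Delta$-edge joins them, and at most one tree edge does.

Consider a *chain*, meaning a maximal path of links together with its two terminal double edges. Suppose two of its double edges contain no tree edge of $T$. The vertices between them are then not connected to the root by tree edges of $T$, so they are one-sided with the color of $T'$. By the previous paragraph, there is only one such vertex. Hence at most two double edges of the chain lack a tree edge of $T$, and the same holds for $T'$. So at most eight links of the chain are not smooth, and the chain contributes at most $36$ edges to $e$.

By connectedness, each chain terminates at a heavy or odd vertex on at least one side. Each end is also joined to such a vertex, directly or through a chain. There are thus at most $h+4\ell$ chains and at most $h+4\ell$ ends. Every edge touches a heavy or odd vertex, belongs to a chain, or is the loop of an end. Hence $e\le38(h+4\ell)\le38(5h+256s)$, which gives (11).

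Now fix the labels of all vertices except the $2s$ endpoints of the chosen edges. To remove the constraint that these endpoints have distinct labels, split $[n]$ into $2s$ classes independently and uniformly. Require the $a$th endpoint to have its label in the $a$th class, average over the splitting, and multiply by $(2s)^{2s}$. This leaves the sum unchanged.

For each splitting, the sum factors into $s$ bilinear forms, one for each chosen edge. The matrix $B$ on such an edge satisfies
$$|x^TBy|\le Cn\|x\|_\infty\|y\|_\infty .$$
Compared with the entrywise bound $n^2\zeta\|x\|_\infty\|y\|_\infty$, this gains a factor $Cn^{-1/2}$.

Bound each of the other $e-s$ edges by $\zeta$, and sum over the remaining labels without restriction. A maximal smooth path with $t'$ double edges contributes at most $n(\nu_n+\zeta)^{t'}$, since $\sum_lM_{jl}^2\le\nu_n+\zeta$. The absolute value of $\Gamma$ is therefore at most
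$$(2s)^{2s}\,(Cn^{-1/2})^s\,n^{b}\,\zeta^e\,(\nu_n+\zeta)^t,$$
where $b$ is the number of non-root vertices after each maximal smooth path is contracted to one vertex.

The contracted graph has $e$ edges, and each contracted vertex has degree four. Summing degrees gives $b-e/2\le-h/12$. By (11), the total exponent of $n$ is at most $\theta e-(h+s)/12\le-\theta e$. Since $s\le\min(e,N)$, the lemma follows. ∎

### D. Counting the terms

Fix $T$ and $e$. Call a node *special* if it lies in a non-smooth vertex of $\Gamma$, or belongs to a pair that was removed but not cleanly. Call all other nodes *ordinary*. Each ordinary node has a partner in the other tree, of the same type and with equally many children.

Suppose first that $e=0$. Then every non-root node was cleanly removed, so $T'$ and the pairing arise from $T$ by reordering children. If $r_u$ is the number of children of $u$, there are at most $\prod_{u\in T}r_u!$ such terms. Their total is at most $w(T)$ for large $n$.

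Now let $e\ge1$. A non-root node in a non-smooth vertex has its own parent edge among the $e$ edges. A removal that is not clean leaves at least one extra edge. Hence there are at most $3e+2\le5e$ special nodes.

Record the following data:

- the special nodes of $T$;
- the number and types of the special nodes of $T'$, and the edges of $T'$ between them;
- the grouping of all special nodes into blocks and noise pairs;
- the summands chosen in the removals that were not clean.

There are at most $(CN^{20})^e$ possible records.

The record and $T$ determine the term up to the order of children in $T'$. To see this, note that an ordinary node of $T$ lies in a smooth vertex if it has a special descendant, and is cleanly removed otherwise. If $u$ is cleanly removed, the parent of its partner is the unique principal node of $T'$ in the block of $u^-$. If $u$ lies in a smooth vertex, its partner is adjacent to the principal nodes of $T'$ in the two neighboring vertices. Those vertices are the blocks of $u^-$ and of the one child of $u$ that was not cleanly removed. Every other edge of $T'$ joins two special nodes and is in the record.

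The order of children in $T'$ contributes a factor $r_u!$ for each ordinary node $u$ of $T$, and at most $r_0!$ for each special node.

Combine these counts with (9) and Lemma 4. For large $n$, an ordinary live node of $T$ with $r$ children contributes at most $r!\,\mathbb Eb_r^2\,(\nu+\kappa)$. The last factor is absent for one node on each maximal smooth path, and there are at most $e$ such paths. An ordinary noise leaf contributes at most $q+\kappa$. The special nodes contribute at most $(CN^2)^{5e}$ in total.

All node weights are bounded below by a positive constant. So the terms with given $T$ and $e\ge1$ have total absolute value at most
$$w(T)\,\big(CN^{32}n^{-\theta}\big)^e .$$
Fix any $c<\theta/32$. For $N\le2n^c$, the sum of these bounds over $e\ge1$ is $o(1)\,w(T)$, uniformly in $T$ and $i$. Summing over $T$ proves the proposition. ∎

## Appendix C: Proof of Part 2 of Theorem 1

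### A. Trees of fixed size

In this appendix, a *proper tree* has no repeat leaves, and each principal node carries a polynomial $\varphi_u$. We require $\mathbb E\varphi_u(X)=0$ when $u$ is live and has at most one child. The tree is *centered* if its root obeys the same rule.

The edges may now carry different matrices. The edge of a live node carries a traceless polynomial in $G$, and the edge of a noise leaf carries a polynomial in $G$ times $H^T$. These polynomials have fixed degrees and convergent coefficients. Define $U_T(i)$ by (4), with $X$ in place of $\tilde X$ and $Z=\sqrt\beta\,W$. A *branch* is an edge at the root together with the subtree below it.

**Lemma 5.** The following hold uniformly in $i$.

(a) The joint moments of finitely many variables $U_T(i)$ converge to those of
$$\varphi_{\rm root}(X)\ :\!\prod_{b}\xi_b\!:\,.$$
The Wick product is over the branches of $T$, and $(\xi_b)$ is a centered Gaussian family independent of $X$. Two noise branches with matrices $V,V'$ have covariance $\lim n^{-1}\operatorname{tr}VV'^T$. Two live branches with matrices $M,M'$ and subtrees $T_1,T_2$ have covariance
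$$\lim n^{-1}\operatorname{tr}MM'\cdot\lim\mathbb E[U_{T_1}(i)U_{T_2}(i)].$$
Branches of different types are uncorrelated.

(b) Let $T$ be centered. Form $T^+$ by attaching it, through an edge carrying a traceless polynomial $M$ in $G$, to a new root carrying $1$. Then $\sum_jM_{ij}U_T(j)-U_{T^+}(i)\to0$ in $L^2$.

*Proof.* Expand a product of tree variables and prune as in Appendix B, using one color per factor. Noise leaves are paired across different colors. A non-root vertex with a single node again has degree at least four and never loses degree. So every pruned vertex consists of two nodes of different colors, and (10) applies with $MM'$ in place of $M^2$.

Suppose an edge survives. Then the root has degree at least two, and all other degrees are at least four. The entrywise bound (1) shows that the value is at most $n^{-1/2+o(1)}$.

In the remaining terms, every pair is cleanly removed. Such terms pair the branches of different factors and, recursively, match the children of paired nodes. Their sum is Wick's formula with the stated covariances. This proves (a).

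The difference in (b) consists of the labelings in which some principal node of $T$ has label $i$. In its second moment, that node lies in the root vertex, and its parent edge survives the pruning. Every term is therefore at most $n^{-1/2+o(1)}$. ∎

### B. Polynomial OAMP

Start from the constant vector $\hat X^0=\mathbb EX$ and iterate
$$r^t=\hat X^t+Q_t(G)H^T(Y-H\hat X^t),\qquad \hat X^{t+1}=\psi_t(r^t),$$
where $Q_t,\psi_t$ are polynomials and $\psi_t$ acts coordinatewise. We require $\int\lambda Q_t\,d\mu=1$, and rescale $Q_t$ by $1+o(1)$ so that $M_t=I-Q_t(G)G$ is traceless. Define $v_0=\operatorname{Var}X$ and
$$\tau_t=v_t\int(1-\lambda Q_t)^2d\mu+\frac1\beta\int\lambda Q_t^2\,d\mu,\qquad v_{t+1}=\mathbb E\big(\psi_t(X+\sqrt{\tau_t}Z)-X\big)^2 .$$
We also require $\mathbb E\psi_t(X+\sqrt{\tau_t}Z)=\mathbb EX$ and $\mathbb E\psi_t'(X+\sqrt{\tau_t}Z)=0$.

First, all moments $n^{-1}\sum_i\mathbb E(r_i^t)^{2l}$ are bounded. To see this, expand the moment, average over $X,W,S$, and remove the distinctness constraints by inclusion–exclusion. The result is $n^{-1}$ times a fixed linear combination of unrestricted sums over connected graphs with even degrees. Such graphs have no bridge. By the bound of Mingo and Speicher [28], the sum over all labelings of a connected bridgeless graph is at most $n$ times the product of the operator norms on its edges.

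Write $A\approx B$ if $n^{-1}\sum_i\mathbb E|A_i-B_i|^l\to0$ for every $l$. For the vectors considered here, the moment bounds and Hölder's inequality make it enough to check $l=2$.

We claim that $\hat X^t-X\approx\sum_TU_T$ for a finite family of centered proper trees, and that this sum has limiting second moment $v_t$. For $t=0$, take a single node carrying $\mathbb EX-x$. Given the claim at time $t$, we have
$$r^t-X=M_t(\hat X^t-X)+Q_t(G)H^TW.$$
Since $\|M_t\|$ is bounded, Lemma 5(b) gives $r^t-X\approx\Xi$, where $\Xi$ is a sum of tree variables with one branch and root function $1$. By Lemma 5(a), the joint moments of $(X_i,\Xi_i)$ converge to those of $(X,\sqrt{\tau_t}Z)$.

Expand $\psi_t(x+\xi)-x=\sum_l\varphi_l(x):\!\xi^l\!:$ in Wick powers for variance $\tau_t$. The requirements on $\psi_t$ say exactly that $\mathbb E\varphi_0(X)=\mathbb E\varphi_1(X)=0$. Compare $\varphi_l(X_i):\!\Xi_i^l\!:$ with the sum of $U_T(i)$ over trees that have root function $\varphi_l$ and $l$ branches chosen from those of $\Xi$. By Lemma 5(a), all moments of their difference tend to zero. These trees are centered, so the claim holds at time $t+1$.

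In particular, for every polynomial $\phi$,
$$\frac1n\,\mathbb E\|\phi(r^t)-X\|^2\ \longrightarrow\ \mathbb E\big(\phi(X+\sqrt{\tau_t}Z)-X\big)^2. \tag{12}$$

It remains to choose the polynomials. Taking $Q_t$ proportional to $(1+\beta\lambda v_t)^{-1}$ would give $\tau_t=L(v_t)$, and normalized polynomial approximations come arbitrarily close.

Since $P$ is sub-Gaussian, polynomials are dense in $L^2$ of the law of $X+\sqrt{\tau_t}Z$. Let $\phi$ be a polynomial with mean $\mathbb EX$ that approximates the conditional mean of $X$. Put
$$\alpha=\mathbb E\phi'(X+\sqrt{\tau_t}Z),\qquad \psi_t(y)=\frac{\phi(y)-\alpha y}{1-\alpha}.$$
This $\psi_t$ meets both requirements. As the approximation improves, Gaussian integration by parts gives $\alpha\to m(\tau_t)/\tau_t$ and $v_{t+1}\to v(\tau_t)$.

By continuity, any fixed number of steps can be made to follow the iterates of $\Phi$ as closely as we wish, and those iterates converge to $\tau^+$. By (12), for each $\varepsilon>0$ there is a decoder whose degree does not depend on $n$ and whose limiting error is at most $m(\tau^+)+\varepsilon$. ∎
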